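\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Carleson Embeddings on Convex Domains]{Carleson Embeddings and the Reproducing Kernel Thesis on Arbitrary Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Carleson Embedding Theorem for the Hardy space of an arbitrary bounded convex domain in $\C^n$. The embedding can be checked on Szeg\H{o} kernels, or on an explicit family of boxes, and the constants depend only on $n$. No smoothness or finite type is assumed. Off-diagonal estimates of the kernel are replaced by Green's formula, with the distance to the boundary as the potential. We also construct a smoothly bounded pseudoconvex domain in $\C^3$ on which the reproducing kernel thesis is false.
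\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Carleson's theorem \cite{Car62} gives two tests for the embedding of the Hardy space $H^2(\D)$ into $L^2(\mu)$. One can compare $\mu$ with arc length on boxes, or one can check the embedding on reproducing kernels. The sufficiency of the second test is known as the reproducing kernel thesis. H\"ormander \cite{Hor} extended the theorem to the ball and to strongly pseudoconvex domains. Petermichl, Treil and Wick \cite{PTW} proved the thesis on the disc and the ball, with explicit constants, using only Green's formula and a bounded potential attached to $\mu$.

How far does the theorem go in $\C^n$? The usual proofs need a quasi-metric that makes the boundary a space of homogeneous type, and pointwise estimates of the Szeg\H{o} kernel. These are available for smooth domains of finite type in $\C^2$ \cite{NRSW} and for smooth convex domains of finite type \cite{McN, MS}. See \cite{KL, DF} for Hardy spaces on the latter. As far as we know, neither test was known for general convex domains, even with $C^\infty$ boundary. We prove both, with no assumption on the boundary.

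Let $\Om\subset\C^n$ be a bounded convex domain, $\sigma$ the surface measure on $\p\Om$, and $\delta(z):=\dist(z,\p\Om)$. The Hardy space $H^p(\Om)$, $0<p<\infty$, is the closure of the holomorphic polynomials in $L^p(\sigma)$. Its elements extend holomorphically to $\Om$ (see Lemma \ref{mean}). Let $S$ be the reproducing kernel of $H^2(\Om)$, and let $k_\la:=S(\cdot,\la)/S(\la,\la)^{1/2}$. For $z\in\Om$ put
\[
P(z):=\{v\in\C^n:\ z+\la v\in\Om\ \text{ for all }|\la|\le1\},\qquad Q(z):=z+10P(z).
\]

\begin{thm}\label{main}
Let $\Om\subset\C^n$ be a bounded convex domain. For a non-negative Borel measure $\mu$ in $\Om$ the following are equivalent:
\begin{itemize}
\item[(i)] There is $A(\mu)<\infty$ such that
\[
\int_\Om|f|^2d\mu\le A(\mu)\|f\|^2_{H^2(\Om)}\qquad\forall f\in H^2(\Om).
\]
\item[(ii)]
\[
C(\mu):=\sup_{\la\in\Om}\int_\Om|k_\la|^2d\mu<\infty .
\]
\item[(iii)]
\[
I(\mu):=\sup_{z\in\Om}\frac{\mu(\Om\cap Q(z))}{\sigma(\p\Om\cap Q(z))}<\infty .
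\]
\end{itemize}
The best constant $A(\mu)$ and the numbers $C(\mu)$, $I(\mu)$ are comparable, with bounds that depend only on $n$. The same is true if the exponent $2$ in \textup{(i)} is replaced by any $p\in(0,\infty)$.
\end{thm}

On the ball, $Q(z)$ is the usual box of size $\delta$ in the complex normal direction and $\sqrt\delta$ in the others. Near a point where the boundary is $\re z_1=-\exp(-1/|z_2|^2)$, the tangential size is $(\log 1/\delta)^{-1/2}$. Analytic discs and corners in the boundary are allowed too.

The implication (iii)$\implies$(i) comes from a maximal theorem. Define the \emph{shadow} of $z$ and the maximal function by
\[
B(z):=\{\zeta\in\p\Om:\dist(\zeta,z+\tfrac14P(z))<2\delta(z)\},\qquad
f^*(\zeta):=\sup_{z:\,\zeta\in B(z)}|f(z)|,
\]
with $\sup\emptyset=0$. On the ball this is a Kor\'anyi maximal function.

\begin{thm}\label{max}
For every bounded convex domain $\Om\subset\C^n$ and $0<p<\infty$,
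\[
\int_{\p\Om}(f^*)^pd\sigma\le c_n\int_{\p\Om}|f|^pd\sigma\qquad\forall f\in H^p(\Om),
\]
where $c_n$ depends only on $n$.
\end{thm}

Convexity cannot be traded for pseudoconvexity, however smooth the boundary is.

\begin{thm}\label{counter}
There exist a bounded pseudoconvex domain $\Om\subset\C^3$ with $C^\infty$ boundary and a measure $\mu$ in $\Om$ which satisfies \textup{(ii)} but not \textup{(i)}.
\end{thm}

Two obstacles have to be passed in Theorem \ref{main}. First, the boxes lack the engulfing property: on the bidisc, boxes of arbitrarily different eccentricity meet near the torus. The shadows, however, do obey a Vitali lemma when they are ordered by $\delta$. Second, the usual proof of (ii)$\implies$(iii) bounds $|k_z|$ from below on $Q(z)$. Such a bound is false already for a triangle in $\C$, where $k_z$ vanishes at the vertices. We show instead that an explicit peak function is close in norm to a controlled combination of kernels. This is done with Green's formula, in the spirit of \cite{PTW}. The potential is a distance function, whose Laplacian turns out to be a Carleson measure.

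The sets $z+P(z)$ are complex versions of Macbeath's regions \cite{Mac}. Their use in complex analysis, and the idea of building peak functions from $n$ supporting hyperplanes, go back to \cite{Fr, McN, NP}. The passage from a maximal theorem to an embedding follows \cite{Hor}. Theorem \ref{counter} uses a Hartogs domain of the kind studied by Sibony \cite{Sib}, together with a finely perforated disc as in homogenization theory \cite{CM}. Failures of the thesis in other spaces were found by Carleson \cite{Car74} and by Nazarov and Volberg \cite{NV}.

\begin{rem}
For the bidisc, $\sigma$ lives on the whole topological boundary. So Theorem \ref{main} does not conflict with \cite{Car74}, which concerns the Hardy space of the torus.
\end{rem}

\begin{rem}
On the ball it is enough to take $\la\in\supp\mu$ in (ii), see \cite{PTW}. We do not obtain this refinement, and we do not optimize constants. The domain in Theorem \ref{counter} has infinite type, and we do not decide the thesis for non-convex domains of finite type.
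\end{rem}

In what follows $X\lesssim Y$ means that $X\le cY$ with $c$ depending only on $n$, and $X\approx Y$ means that $X\lesssim Y\lesssim X$. Lebesgue measure is denoted by $dV$ or $|\cdot|$, and by $dA$ in the plane. For a bounded convex open set $U$ we write $\sigma_U$ for the surface measure on $\p U$. Its total mass increases with $U$, and $\sigma_U$ depends weakly continuously on $U$ in the Hausdorff metric, see \cite{Sch}.

\section{The Embedding Theorem for Convex Domains}

\subsection{Boxes and Shadows}
The set $P(z)$ is the open unit ball of a complex norm $\|\cdot\|_z$. The largest Euclidean ball about $0$ inside it has radius $\delta(z)$, so $\|v\|_z\le|v|/\delta(z)$. Put
\[
Q(z,t):=z+tP(z),\qquad m(z):=\frac{|P(z)|}{\delta(z)},
\]
and for $k\ge1$
\[
B_k(z):=\{\zeta\in\p\Om:\dist(\zeta,Q(z,\tfrac14))<2^k\delta(z)\}\subset Q(z,2^{k+1}).
\]
Thus $B(z)=B_1(z)$. Let $e=e(z)$ be a unit vector with $z+\delta(z)e\in\p\Om$. A supporting hyperplane at this point is tangent to the inscribed ball. Hence
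\begin{equation}\label{slab}
\re\La x-z,e\Ra<\delta(z)\quad(x\in\Om),\qquad|\La v,e\Ra|<\delta(z)\quad(v\in P(z)).
\end{equation}

\begin{lm}\label{norms}
Let $x,z\in\Om$ and $\|x-z\|_z\le t$. Then:
\begin{itemize}
\item[(a)] $P((1-s)x+sz)\supset sP(z)$ for $0<s\le1$;
\item[(b)] $P(x)\subset(1+t)P(z)$, and so $\delta(x)\le(1+t)\delta(z)$;
\item[(c)] $P(x)\supset(1-t)P(z)$ if $t<1$.
\end{itemize}
\end{lm}

\begin{proof}
Part (a) is convexity and (c) is the triangle inequality. If $t'>t$, then $x':=z-(x-z)/t'\in\Om$ and $z=(x+t'x')/(1+t')$. By (a), $P(z)\supset P(x)/(1+t')$. Letting $t'\to t$ gives (b).
\end{proof}

\begin{lm}\label{area}
For every bounded convex open set $U$, every $z\in\Om$ and $t>0$,
\[
\sigma_U(Q(z,t))\le2n\,t^{2n-1}m(z).
\]
Moreover, $\sigma(B(z))\approx\sigma(\p\Om\cap Q(z))\approx m(z)$.
\end{lm}

\begin{proof}
The set $\p U\cap Q(z,t)$ lies in the boundary of the convex set $U\cap Q(z,t)$. So its area is at most $t^{2n-1}$ times the area of $\p P(z)$. If $\mathbf n$ is the outer normal, the divergence theorem gives
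\[
2n|P(z)|=\int x\cdot\mathbf n\,d\sigma_{P(z)}\ge\delta(z)\,\sigma_{P(z)}(\p P(z)).
\]
This proves the upper bounds.

By \eqref{slab}, the ray from any $x\in Q(z,\frac14)$ in the direction $e$ leaves $\Om$ within distance $\frac54\delta(z)$, hence at a point of $B(z)$. So the orthogonal projection of $B(z)$ along $e$ covers that of $Q(z,\frac14)$. The latter set lies in a slab of width $\delta(z)/2$ orthogonal to $e$. Therefore $\sigma(B(z))\ge2|Q(z,\frac14)|/\delta(z)\gtrsim m(z)$.
\end{proof}

\begin{lm}\label{vitali}
Let $E\subset\Om$ and $k\ge1$. There are at most countably many points $z_i\in E$ such that the sets $B_k(z_i)$ are disjoint and
\[
E\subset\bigcup_iQ(z_i,5\cdot2^k),\qquad\bigcup_{z\in E}B(z)\subset\bigcup_iQ(z_i,30\cdot2^k).
\]
\end{lm}

\begin{proof}
Split $E$ into classes according to the dyadic size of $\delta$. Going through the classes in decreasing order, choose maximal disjoint families of sets $B_k$. The resulting family is countable, because each shadow has positive measure. For each $z'\in E$ there is a chosen point $z$ with $B_k(z)\cap B_k(z')\neq\emptyset$ and $\delta(z')\le2\delta(z)$.

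Then there are $x\in Q(z,\frac14)$ and $x'\in Q(z',\frac14)$ with $|x-x'|<3\cdot2^k\delta(z)$. Hence $\|x'-z\|_z<t:=\frac14+3\cdot2^k$. By Lemma \ref{norms}(c) we have $\|z'-x'\|_{x'}\le\frac13$, and so $\|z'-x'\|_z\le(1+t)/3$ by (b). Adding, we get $\|z'-z\|_z<5\cdot2^k$. Using (b) once more, $B(z')\subset Q(z',4)\subset Q(z,30\cdot2^k)$.
\end{proof}

\subsection{Peak Functions and a Mean Value Inequality}
Functions holomorphic near $\overline\Om$ are uniform limits of polynomials on $\overline\Om$, so they belong to every $H^p(\Om)$.

\begin{lm}\label{peak}
For each $z\in\Om$ there is a function $f_z$, holomorphic and without zeros in a convex neighborhood of $\overline\Om$, such that $f_z(z)=1$, $|f_z|\gtrsim1$ on $\Om\cap Q(z)$, and
\[
|f_z(\zeta)|\lesssim(1+\|\zeta-z\|_z)^{-n-1},\qquad|\nabla f_z(\zeta)|\lesssim1/\delta(z)\qquad(\zeta\in\overline\Om).
\]
Consequently $\|f_z\|_{H^2}^2\lesssim m(z)$, and for convex open $U\subset\Om$ and $R\ge1$
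\begin{equation}\label{tail}
\int_{\p U\setminus Q(z,R)}|f_z|^2d\sigma_U\lesssim R^{-3}m(z).
\end{equation}
\end{lm}

\begin{proof}
Let $\mathcal L$ be the compact set of complex linear forms $\ell$ with $\re\ell(\zeta-z)\le1$ on $\Om$. By the Hahn--Banach theorem, $\|v\|_z=\max_{\ell\in\mathcal L}|\ell(v)|$. Choose $\ell_1,\dots,\ell_n\in\mathcal L$ whose determinant has maximal modulus. By Cramer's rule, every $\ell\in\mathcal L$ is a combination of the $\ell_j$ with coefficients of modulus at most $1$. Hence
\[
\max_j|\ell_j(v)|\le\|v\|_z\le\sum_j|\ell_j(v)|.
\]
Put
\[
f_z(\zeta):=\prod_{j=1}^n\bigl(1-\tfrac12\ell_j(\zeta-z)\bigr)^{-n-1}.
\]
If $\re w\le1$ then $|1-w/2|\approx1+|w|$, and the pointwise bounds follow. The integral bounds are obtained by applying Lemma \ref{area} to dyadic dilates of $Q(z,1)$ and of $Q(z,R)$.
\end{proof}

\begin{lm}\label{mean}
For every polynomial $f$, every $q>0$ and $z\in\Om$,
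\[
|f(z)|^q\lesssim\frac1{m(z)}\sum_{k\ge1}4^{-nk}\int_{B_k(z)}|f|^qd\sigma .
\]
\end{lm}

\begin{proof}
Write $\delta=\delta(z)$ and $e=e(z)$. Fix $x\in Q(z,\frac14)$. The slice $G:=\{\la\in\C:x+\la e\in\Om\}$ is convex and contains the disc $|\la|<\frac34\delta$. By \eqref{slab} it lies in the half-plane $\re\la<\frac54\delta$.

Suppose that $\la\mapsto f(x+\la e)$ is not identically zero. Divide it by the finite Blaschke product of $G$ formed from its zeros in $G$. We get a function $F$, continuous on $\overline G$ and zero-free in $G$, with $|F|=|f|$ on $\p G$ and $|F(0)|\ge|f(x)|$. Cauchy's formula for $F^q\,(1-\la/2\delta)^{-2n}$ gives
\[
|f(x)|^q\lesssim\frac1\delta\int_{\p G}\frac{|f(x+\la e)|^q}{(1+|\la|/\delta)^{2n}}|d\la|
\lesssim\frac1\delta\sum_{k\ge1}4^{-nk}\int_{(x+\C e)\cap B_k(z)}|f|^qds,
\]
where $ds$ is arc length. This is trivially true if $f$ vanishes on the slice.

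Since $|f|^q$ is plurisubharmonic and $P(z)$ is balanced, $|f(z)|^q$ is at most the average of $|f(x)|^q$ over $Q(z,\frac14)$. By \eqref{slab}, each complex line parallel to $e$ meets $Q(z,\frac14)$ in a set of area less than $\delta^2$. By the coarea formula, the integral of $\int_{\text{line}\cap B_k(z)}|f|^qds$ over all such lines is at most $\int_{B_k(z)}|f|^qd\sigma$. So averaging gives the claim, with the factor $\delta^{-1}\delta^2/|P(z)|=1/m(z)$.
\end{proof}

In particular, convergence in $H^p(\Om)$ implies locally uniform convergence in $\Om$. Lemma \ref{mean} with $q=2$ and Lemma \ref{peak} give the following.

\begin{cor}\label{diag}
$S(z,z)\approx1/m(z)$ for all $z\in\Om$.
\end{cor}

For convex domains with $C^2$ boundary, and with constants depending on the domain, this follows from \cite{CF} and \cite{NP}.

\subsection{Proof of Theorem \ref{max} and of (i)$\iff$(iii)}
For $F\ge0$ on $\p\Om$ put
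\[
M_kF(\zeta):=\sup_{z:\,\zeta\in B(z)}\frac1{m(z)}\int_{B_k(z)}F\,d\sigma .
\]
This function is lower semicontinuous. By Lemma \ref{area}, $\|M_kF\|_\infty\lesssim2^{(2n-1)k}\|F\|_\infty$. Apply Lemma \ref{vitali} to the set of all $z$ with $\int_{B_k(z)}F\,d\sigma>s\,m(z)$. We get
\[
\sigma\{M_kF>s\}\lesssim2^{(2n-1)k}\sum_im(z_i)\le\frac{2^{(2n-1)k}}s\int_{\p\Om}F\,d\sigma .
\]
By Marcinkiewicz interpolation, the norm of $M_k$ on $L^2(\sigma)$ is $\lesssim2^{(2n-1)k}$. For a polynomial $f$, Lemma \ref{mean} gives
\[
(f^*)^{p/2}\lesssim\sum_{k\ge1}4^{-nk}M_k(|f|^{p/2}).
\]
Taking $L^2(\sigma)$ norms proves Theorem \ref{max} for polynomials. Fatou's lemma extends it to $H^p(\Om)$. \hfill\qed

\medskip

Now assume (iii), and apply Lemma \ref{vitali} with $k=1$ to $E=\{|f|>s\}$. The shadows $B(z_i)$ are disjoint and lie in $\{f^*>s\}$. Hence
\[
\mu\{|f|>s\}\le\sum_i\mu(\Om\cap Q(z_i))\lesssim I(\mu)\sum_i\sigma(B(z_i))\le I(\mu)\,\sigma\{f^*>s\}.
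\]
Together with Theorem \ref{max} this gives
\begin{equation}\label{emb}
\int_\Om|f|^pd\mu\lesssim I(\mu)\|f\|_{H^p(\Om)}^p .
\end{equation}
Conversely, testing the embedding of $H^p(\Om)$ on $f_z^{2/p}$ shows that $I(\mu)$ is bounded by a multiple of the embedding constant.

Since $C(\mu)\le A(\mu)$ is obvious, it remains to prove that $A(\mu)\lesssim C(\mu)$ for $p=2$.

\section{The Reproducing Kernel Thesis for Convex Domains}

In this section $\|\cdot\|$ and $\La\cdot,\cdot\Ra$ refer to $H^2(\Om)$.

\subsection{The Distance Function as a Carleson Potential}
Let $U\subset\Om$ be open and convex, and put $\rho(x):=\dist(x,\p U)$ for $x\in U$. The function $\rho$ is concave, so
\[
\kappa:=-\Delta\rho
\]
is a non-negative measure in $U$. For every Lipschitz $\phi$ with compact support in $U$ we have, by mollification,
\begin{equation}\label{parts}
\int\phi\,d\kappa=\int\nabla\phi\cdot\nabla\rho\,dV=4\sum_j\int\bar\p_j\phi\,\p_j\rho\,dV.
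\end{equation}
Also $4\sum_j|\p_j\rho|^2=|\nabla\rho|^2=1$ almost everywhere. The sets $U^\tau:=\{\rho>\tau\}$ are convex, and by the coarea formula
\begin{equation}\label{layer}
\omega_t:=\frac1t\mathbf 1_{U\cap\{\rho<t\}}\,dV=\frac1t\int_0^t\sigma_{U^\tau}\,d\tau .
\end{equation}

\begin{lm}\label{pot}
If $\nu$ is any of the measures $\sigma_U|_\Om$, $\omega_t$, $\kappa$, then
\[
\int|G|^2d\nu\lesssim\|G\|^2\qquad\forall G\in H^2(\Om).
\]
\end{lm}

\begin{proof}
By \eqref{emb} it suffices to show that $\nu(Q(y))\lesssim m(y)$ for all $y\in\Om$. For the first two measures this follows from Lemma \ref{area} and \eqref{layer}.

For $\kappa$, put
\[
\chi(x):=\min\{1,(11-\|x-y\|_y)_+\},\qquad\eta_b:=\min\{1,(\rho/b-1)_+\},\quad b>0.
\]
Then $|\nabla\chi|\le1/\delta(y)$, and \eqref{parts} with $\phi=\eta_b\chi$ gives
\[
\int\eta_b\chi\,d\kappa\le2\,\omega_{2b}(Q(y,11))+\frac{|Q(y,11)|}{\delta(y)}\lesssim m(y).
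\]
Now let $b\to0$.
\end{proof}

We will use Green's formula in the following form, in which no derivative falls on $G$.

\begin{lm}\label{green}
Let $G$ and $f$ be holomorphic near $\overline U$, let $t>0$, and put $\theta:=(1-\rho/t)_+$. Then
\[
\int G\bar f\,d\sigma_U=\int G\bar f\,d\omega_t+\int\theta\,G\bar f\,d\kappa-4\sum_j\int_U\theta\,G\,\overline{\p_jf}\,\p_j\rho\,dV .
\]
\end{lm}

\begin{proof}
Apply the complex form of \eqref{parts} to $\phi=\eta_b\theta G\bar f$, and recall that $\bar\p_jG=0$. We get
\[
\int\eta_b\theta\,G\bar f\,d\kappa=\frac1b\int_{b<\rho<2b}\theta\,G\bar f\,dV-\int\eta_bG\bar f\,d\omega_t+4\sum_j\int_U\eta_b\theta\,G\,\overline{\p_jf}\,\p_j\rho\,dV .
\]
Let $b\to0$. The measure $\kappa$ is finite by Lemma \ref{pot}. The first term on the right tends to $\int G\bar f\,d\sigma_U$, because $\sigma_{U^\tau}\to\sigma_U$ weakly.
\end{proof}

\subsection{Green's Formula and the Proof of Theorem \ref{main}}
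The next lemma is the main step. It says that a function almost orthogonal to all the $k_y$ is almost orthogonal to the normalized peak functions, uniformly over all convex domains.

\begin{lm}\label{key}
For every $\e>0$ there is $K$, depending only on $\e$ and $n$, such that for all $z\in\Om$ and $G\in H^2(\Om)$
\[
|\La G,f_z\Ra|\le m(z)^{1/2}\Bigl(\e\|G\|+K\sup_{y\in\Om}|\La G,k_y\Ra|\Bigr).
\]
\end{lm}

\begin{proof}
We may assume that $G$ is a polynomial. Write $f=f_z$, $m=m(z)$, $\delta=\delta(z)$. Let $R\ge1$ and $a,s\in(0,1)$ be parameters, and put
\[
U:=\Om\cap Q(z,R),\qquad t:=a\delta,\qquad U_s:=z+(1-s)(U-z).
\]
Note that $\rho(z)=\delta$, and that $\omega_t(U)\le\sigma_U(\p U)\lesssim R^{2n}m$.

\emph{Step 1: localization.} The surfaces $\p\Om$ and $\p U$ differ only on $\p\Om\setminus Q(z,R)$ and on $\Om\cap\p U$. Both sets lie outside $Q(z,R)$. The Cauchy--Schwarz inequality, \eqref{tail} and Lemma \ref{pot} give
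\[
\Bigl|\La G,f\Ra-\int G\bar f\,d\sigma_U\Bigr|\lesssim R^{-3/2}m^{1/2}\|G\|.
\]
We now expand $\int G\bar f\,d\sigma_U$ by Lemma \ref{green}.

\emph{Step 2: the terms containing $\theta$.} By concavity of $\rho$, for $0<\tau<\delta$ the set $U^\tau$ contains $U_{\tau/\delta}$. So the area of its boundary is at least $(1-\tau/\delta)^{2n-1}\sigma_U(\p U)$. Lemma \ref{green} with both functions equal to $1$, together with \eqref{layer}, yields
\[
\int\theta\,d\kappa=\sigma_U(\p U)-\omega_t(U)\le2na\,\sigma_U(\p U)\lesssim aR^{2n}m .
\]
Since $|f|\lesssim1$ and $\theta^2\le\theta$, Lemma \ref{pot} gives
\[
\Bigl|\int\theta\,G\bar f\,d\kappa\Bigr|\lesssim a^{1/2}R^nm^{1/2}\|G\|.
\]
Since $|\nabla f|\lesssim1/\delta=a/t$, the last term in Lemma \ref{green} is
\[
\lesssim a\int|G|\,d\omega_t\lesssim aR^nm^{1/2}\|G\|.
\]

\emph{Step 3: the term $\int G\bar f\,d\omega_t$.} We have $|U\setminus U_s|\le2ns|U|\lesssim sR^{2n}m\delta$. Thus $\omega_t(U\setminus U_s)\lesssim(s/a)R^{2n}m$, and by Lemma \ref{pot}
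\[
\int_{U\setminus U_s}|Gf|\,d\omega_t\lesssim(s/a)^{1/2}R^nm^{1/2}\|G\|.
\]
For $y\in U_s$, Lemma \ref{norms} gives $P(y)\supset sP(z)$ and $\delta(y)\le2R\delta$. So $m(y)\ge s^{2n}m/2R$, and by Corollary \ref{diag}
\[
|G(y)|=S(y,y)^{1/2}|\La G,k_y\Ra|\lesssim R^{1/2}s^{-n}m^{-1/2}|\La G,k_y\Ra|.
\]
Therefore
\[
\int_{U_s}|Gf|\,d\omega_t\lesssim R^{2n+1}s^{-n}m^{1/2}\sup_y|\La G,k_y\Ra|.
\]

The total coefficient of $m^{1/2}\|G\|$ is $\lesssim R^{-3/2}+a^{1/2}R^n+(s/a)^{1/2}R^n$. We make it less than $\e$ by choosing first $R$, then $a$, then $s$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Assume (ii). Since $k_\la(\la)\neq0$, the measure $\mu$ is locally finite. By monotone convergence we may assume that it has compact support in $\Om$, so that $A(\mu)<\infty$.

Fix $z\in\Om$, put $N:=\|f_z\|_{L^2(\mu)}$, and define $G\in H^2(\Om)$ by
\[
\La G,g\Ra=\int_\Om f_z\,\bar g\,d\mu\qquad\forall g\in H^2(\Om).
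\]
Then
\[
\La G,f_z\Ra=N^2,\qquad\|G\|\le A(\mu)^{1/2}N,\qquad|\La G,k_y\Ra|\le C(\mu)^{1/2}N .
\]
Lemma \ref{key} gives $N\le m(z)^{1/2}\bigl(\e A(\mu)^{1/2}+KC(\mu)^{1/2}\bigr)$. On the other hand, $\mu(\Om\cap Q(z))\lesssim N^2$ by Lemma \ref{peak}. Taking the supremum over $z$ and using \eqref{emb}, we get
\[
A(\mu)\lesssim I(\mu)\lesssim\e^2A(\mu)+K^2C(\mu).
\]
Choose $\e$, depending only on $n$, so that the first term can be absorbed. Then $A(\mu)\lesssim C(\mu)$, and Theorem \ref{main} is proved. \hfill\qed

\section{A Pseudoconvex Domain Where the Thesis Fails}

We first find weighted Bergman spaces on the disc in which the thesis holds only with a large constant. Then we place a sequence of them in the boundary of one smooth domain.

\subsection{A Weighted Bergman Space on the Disc}

\begin{lm}\label{plane}
For every $\e>0$ there are a finite set $\Lambda\subset\D$, a number $r>0$ and a finite measure $\nu$ with compact support in $\D$ with the following property. Put
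\[
\vf(z):=\sum_{a\in\Lambda}\log\max\{|z-a|,r\},
\]
and let $X$ be the space of holomorphic functions in $L^2(\D,e^{-2\vf}dA)$. Then every normalized reproducing kernel $k$ of $X$ satisfies $\|k\|^2_{L^2(\nu)}\le\e$, but $\|\Pi\|_{L^2(\nu)}\ge\|\Pi\|_X$ for some polynomial $\Pi\ne0$.
\end{lm}

\begin{proof}
Let $d>0$ be small; below, $o(1)$ refers to $d\to0$. Let $\Lambda$ be the set of points $a\in d(\Z+i\Z)$ with $|a|<1-d$. Let $D_a$ be the disc of radius $d/4$ about $a$, and take $r<d/4$. Put
\[
\Pi(z):=\prod_{a\in\Lambda}(z-a),\qquad E:=\{|z|<\tfrac12\}\setminus\bigcup_aD_a,\qquad d\nu:=2\pi|\Pi|^{-2}\mathbf 1_E\,dA .
\]
The elements of $X$ are the functions $\Pi h$ with
\[
h=h_0+\sum_a\frac{c_a}{z-a},
\]
where $h_0$ is in the unweighted Bergman space $A^2$ of $\D$. The norm of $\Pi h$ is
\[
\|h\|_W^2:=\int_\D|h|^2W\,dA,\qquad W:=\prod_a\min\{1,|z-a|^2/r^2\},
\]
and $\|\Pi h\|^2_{L^2(\nu)}=2\pi\int_E|h|^2dA$. For small $d$ the area of $E$ exceeds $\frac12$. Taking $h=1$ gives the assertion about $\Pi$.

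Write $1/(z-a)=u_a+v_a$, where $u_a$ is the convolution of $1/z$ with $\mathbf 1_{D_a}/|D_a|$. Then
\[
v_a=\frac{1-16|z-a|^2/d^2}{z-a}\,\mathbf 1_{D_a}.
\]
The weight $W$ is radial on each $D_a$. So in $L^2(W\,dA)$ the functions $v_a$ are orthogonal to each other and to $A^2$. They have a common squared norm $H=2\pi\log(d/r)+O(1)$. Choose $r$ so that
\[
H=d^{-2}\sqrt{\log(1/d)} .
\]
Then $r/d\to0$. By subharmonicity, $\int|h_0|^2(1-W)\,dA\le(4r/d)^2\|h_0\|_{A^2}^2$. By Young's inequality,
\[
\Bigl\|\sum_ac_au_a\Bigr\|_{L^2(\D)}\lesssim d^{-1}\|c\|_{\ell^2}=o(1)H^{1/2}\|c\|_{\ell^2}.
\]
Since the $v_a$ vanish on $E$, it follows that, uniformly in $h$,
\begin{align}
\|h\|_W^2&=(1+o(1))\bigl(\|h_0\|_{A^2}^2+H\|c\|_{\ell^2}^2\bigr),\label{split}\\
\|h\|_{L^2(E)}&\le\|h_0\|_{L^2(\{|z|<1/2\})}+o(1)\|h\|_W.\label{bulk}
\end{align}

Let $\Pi h$ be the normalized kernel of $X$ at a point $z\in\D$, which may depend on $d$, and let $g$ be a fixed polynomial. If $z\in\Lambda$ then $\La g,h\Ra_W=0$. Otherwise $|\La g,h\Ra_W|=|g(z)|/L$, where $L$ is the norm of evaluation at $z$ with respect to $\|\cdot\|_W$. By \eqref{split},
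\[
L^2\gtrsim\frac1H\sum_{a\in\Lambda}\frac1{|z-a|^2}\gtrsim\frac{\log(1/d)}{Hd^2}=\sqrt{\log(1/d)}.
\]
So $\La g,h\Ra_W\to0$ uniformly in $z$. Polarizing \eqref{split}, we get $\La g,h_0\Ra_{A^2}\to0$. Thus $h_0\to0$ weakly in $A^2$, and hence uniformly on the disc of radius $\frac12$. By \eqref{bulk}, $\|h\|_{L^2(E)}\to0$ uniformly in $z$, which proves the lemma.
\end{proof}

\subsection{The Domain and the Proof of Theorem \ref{counter}}
For $j\ge1$ let $\Delta_j:=\{|z-2^{-j}|\le2^{-j-2}\}$, and put $L:=\{0\}\cup\bigcup_j\Delta_j$. Apply Lemma \ref{plane} with $\e=4^{-j}$ and move the result to $\Delta_j$ by an affine map. This gives $\vf_j$, $X_j$, $\nu_j$, $\Pi_j$. Adding a constant to $\vf_j$ and rescaling $\nu_j$, we may assume that $e^{-\vf_j}\le1/j$ on $\Delta_j$. Put
\[
K_j:=\{(z,y)\in\C^2:z\in\Delta_j,\ |y|\le e^{-\vf_j(z)}\},\qquad K:=\{0\}\cup\bigcup_jK_j .
\]
We regard $\nu_j$ as a measure on $\{y=0\}$. Its support is compact in the interior of $K_j$.

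The compact set $K$ is polynomially convex. Indeed, each $K_j$ is defined by finitely many polynomial inequalities. The complement of $L$ is connected, so the hull of $K$ lies over $L$. By Runge's theorem, the indicators of $\Delta_j$ and of $\{0\}\cup\bigcup_{i\ge j}\Delta_i$ are uniform limits of polynomials on $L$. So the part of the hull over $\Delta_j$ is $K_j$, and over $z=0$ we have $|y|\le1/j$ for all $j$.

Choose polynomials $q_i$ with $|q_i|\le1$ on $K$ such that the sets $\{|q_i|>1\}$ cover $\C^2\setminus K$. Include small multiples of the two coordinates among them. Let $\chi$ be smooth and convex, zero on $(-\infty,1]$ and positive on $(1,\infty)$. If $b_i>0$ decrease fast enough, then
\[
\psi:=\sum_ib_i\,\chi(|q_i|^2)
\]
is smooth and plurisubharmonic, vanishes exactly on $K$, and tends to infinity at infinity. Dividing $\psi$ by a large regular value, we may assume that $1$ is a regular value and that $K$ lies in one component $U$ of $\{\psi<1\}$. Then
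\[
\Om:=\{(\zeta,w)\in U\times\C:\ |w|^2+\psi(\zeta)<1\}
\]
is a bounded pseudoconvex domain with $C^\infty$ boundary.

Multiplying $\sigma$ by a constant does not affect (i) or (ii), so we divide it by $2\pi$. By rotation in $w$ we have $H^2(\Om)=\bigoplus_{k\ge0}w^kH_k$. Here $H_k$ is a space of holomorphic functions on $U$ that contains the polynomials and carries the norm of $L^2(W_k\,dV)$, where
\[
W_k:=(1-\psi)^k\bigl(1-\psi+\tfrac14|\nabla\psi|^2\bigr)^{1/2}.
\]
Note that $W_k$ decreases to $\mathbf 1_K$, and that $W_k=1$ on $K$.

Let $Z$ be the closure of the polynomials in $L^2(K,dV)$. By the Oka--Weil theorem, restrictions to $K$ of elements of $H_k$ belong to $Z$. (So the argument applies both to the closure of the polynomials in $L^2(\sigma)$ and to the classical Hardy space of $\Om$.) Let $S_k$ be the reproducing kernel of $H_k$, and put
\[
g_{k,\zeta}:=\frac{S_k(\cdot,\zeta)}{S_k(\zeta,\zeta)^{1/2}},\qquad\beta_{j,k}:=\sup_{\zeta\in U}\|g_{k,\zeta}\|^2_{L^2(\nu_j)} .
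\]

\begin{lm}\label{limit}
For each $j$ the sequence $(\beta_{j,k})_k$ is bounded, and $\limsup_{k}\beta_{j,k}\le4^{-j}$. Moreover, there is a polynomial $p_j\neq0$ with $\|p_j\|^2_{L^2(\nu_j)}\ge\frac14\|p_j\|_Z^2$.
\end{lm}

\begin{proof}
By Runge's theorem, $Z$ contains the subspace $Z_j:=\{\mathbf 1_{K_j}f(z):f\in X_j\}$. On it the squared norm is $\pi\|f\|_{X_j}^2$. Approximating $\mathbf 1_{K_j}\Pi_j$ uniformly on $K$ gives $p_j$. The orthogonal projection of $g\in Z$ onto $Z_j$ is $\mathbf 1_{K_j}g(z,0)$, so it has the same norm in $L^2(\nu_j)$ as $g$.

The functions $g_{k,\zeta}$ lie in the unit ball of $Z$, which gives boundedness. Take any $k_i\to\infty$ and $\zeta_i\in U$, and put $g_i:=g_{k_i,\zeta_i}$. The numbers $S_k(\zeta,\zeta)\ge(\int_UW_0\,dV)^{-1}$ are bounded below. So, after passing to a subsequence,
\[
g_i\to g\ \text{ weakly in }Z,\qquad\zeta_i\to\zeta=(z,y),\qquad S_{k_i}(\zeta_i,\zeta_i)^{-1/2}\to c .
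\]
Then $g_i\to g$ uniformly on $\supp\nu_j$. For a polynomial $p$ we have $\int_{U\setminus K}|p|^2W_{k}\,dV\to0$, and therefore
\[
\La p,g\Ra_Z=\lim_i\La p,g_i\Ra_{H_{k_i}}=c\,p(\zeta).
\]
Applying Runge's theorem on $L\cup\{z\}$, we obtain $\La\mathbf 1_{K_j}f,g\Ra_Z=c\,\mathbf 1_{\Delta_j}(z)f(z)$ for every polynomial $f$ in one variable.

Polynomials are dense in $X_j$, and evaluation at a point of $\p\Delta_j$ is unbounded on them. So the projection of $g$ onto $Z_j$ is either zero or a multiple of a reproducing kernel of $X_j$. Its norm in $X_j$ is at most $1$. By Lemma \ref{plane}, $\|g\|_{L^2(\nu_j)}^2\le4^{-j}$.
\end{proof}

For $0<r<1$ let $\mu_{j,r}$ be the measure $(1-r^2)\nu_j$ placed on the slice $\{w=r\}$. It is supported in $\Om$. The kernel of $H^2(\Om)$ is
\[
S((\zeta',w'),(\zeta,w))=\sum_k(w'\bar w)^kS_k(\zeta',\zeta).
\]
By the Minkowski and Cauchy--Schwarz inequalities, for every $\la=(\zeta,w)\in\Om$,
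\begin{align*}
\int|S(\cdot,\la)|^2d\mu_{j,r}&\le(1-r^2)\Bigl(\sum_kr^k|w|^kS_k(\zeta,\zeta)^{1/2}\beta_{j,k}^{1/2}\Bigr)^2\\
&\le S(\la,\la)\,(1-r^2)\sum_kr^{2k}\beta_{j,k}.
\end{align*}
By Lemma \ref{limit}, $C(\mu_{j,r})\le2\cdot4^{-j}$ when $r$ is close to $1$.

On the other hand, for $F(\zeta,w):=p_j(\zeta)/(1-rw)$ we have
\[
\frac{\int|F|^2d\mu_{j,r}}{\|F\|^2_{H^2(\Om)}}=\frac{\|p_j\|^2_{L^2(\nu_j)}}{(1-r^2)\sum_kr^{2k}\|p_j\|_{H_k}^2}\longrightarrow\frac{\|p_j\|^2_{L^2(\nu_j)}}{\|p_j\|_Z^2}\ge\frac14
\]
as $r\to1$. So we can fix $r_j$ with $C(\mu_{j,r_j})\le2\cdot4^{-j}$ and $A(\mu_{j,r_j})\ge\frac15$. The measure
\[
\mu:=\sum_{j\ge1}2^j\mu_{j,r_j}
\]
has $C(\mu)\le2$, while $A(\mu)\ge2^j/5$ for every $j$. This proves Theorem \ref{counter}. \hfill\qed

\section{An application to interpolating sequences}

Let $\Om$ again be a bounded convex domain, and let $\{\la_j\}$ be distinct points of $\Om$. The sequence is \emph{interpolating for $H^2(\Om)$} if the kernels $k_{\la_j}$ form a Riesz sequence. It is \emph{interpolating for $H^\infty(\Om)$ with constant $M$} if every sequence of numbers of modulus at most $1$ is the sequence of values at the $\la_j$ of a holomorphic function bounded by $M$. Theorem \ref{main} relates both notions to the packing condition
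\begin{equation}\label{pack}
\sum_{\la_j\in Q(z)}\frac{|P(\la_j)|}{\delta(\la_j)}\le T\,\frac{|P(z)|}{\delta(z)}\qquad\forall z\in\Om. \tag{P}
\end{equation}

\begin{cor}
A sequence satisfies \eqref{pack} for some $T$ if and only if it is a finite union of interpolating sequences for $H^2(\Om)$. A sequence that is interpolating for $H^\infty(\Om)$ with constant $M$ satisfies \eqref{pack} with $T\lesssim M^2$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the measure with mass $m(\la_j)$ at $\la_j$. By Corollary \ref{diag}, the best $T$ in \eqref{pack} is comparable to the best constant $T'$ in the Bessel inequality
\[
\sum_j|\La f,k_{\la_j}\Ra|^2\le T'\|f\|_{H^2(\Om)}^2 .
\]
A finite union of Riesz sequences is a Bessel sequence. Conversely, by the theorem of Marcus, Spielman and Srivastava \cite{MSS} (the Feichtinger conjecture), every Bessel sequence of unit vectors is a finite union of Riesz sequences. This proves the first claim.

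For the second we use a standard averaging argument, cf.~\cite{Var}. Given signs $\e_j=\pm1$, take $h$ with $|h|\le M$ and $h(\la_j)=\e_j$. The dilates of $h$ about a point of $\Om$ are multipliers of $H^2(\Om)$ of norm at most $M$, and the kernels are eigenvectors of their adjoints. Letting the dilates tend to $h$, we get for finite sums
\[
\Bigl\|\sum_ja_jk_{\la_j}\Bigr\|^2\le M^2\Bigl\|\sum_j\e_ja_jk_{\la_j}\Bigr\|^2 .
\]
The average of the right side over all signs is $M^2\sum_j|a_j|^2$. By duality, $T'\le M^2$.
\end{proof}

\end{document}
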